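\documentclass[11pt,reqno]{amsart}

\usepackage[text={155mm,230mm},centering]{geometry}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\ac}{\textup{!`}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\rH}{\mathrm H}
\newcommand{\Sym}{\mathrm{Sym}^2}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Z}{\mathbb Z}

\title[Calabi-Yau algebras and surgery]
{Calabi-Yau algebras, shifted bi-symplectic structures and surgery}
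\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen and Eshmatov constructed a strict shifted bi-symplectic structure from
every Koszul Calabi-Yau algebra. In dimension $n\ge5$ we determine exactly which
connective Calabi-Yau DG algebras of finite type admit such a structure, with no
assumption of Koszulity, weight grading or completeness. The volume class must be
exact, and an obstruction in the $L$-theory of the enveloping algebra must vanish.
The same two conditions characterize uncompleted Ginzburg DG algebras.
In dimension $3$ the characterization holds up to a homological epimorphism.
The obstruction vanishes for aspherical principal circle bundles, and it is nonzero
for an explicit exact Calabi-Yau hypersurface in every dimension $n\ge3$.

\noindent{\bf Keywords:} Calabi-Yau algebra, bi-symplectic structure, superpotential, $L$-theory
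\end{abstract}

\maketitle

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Ginzburg's Calabi-Yau algebras \cite{Gin} are the associative algebras that satisfy
Poincar\'e duality as bimodules over themselves. Many of them come from
noncommutative symplectic geometry. A free graded algebra with a bi-symplectic form,
in the sense of \cite{CBEG}, and a superpotential determines a Calabi-Yau DG algebra,
now called a {\it Ginzburg DG algebra}.

Chen and Eshmatov \cite[Theorem 4.6]{CE} went in the opposite direction. For a Koszul
Calabi-Yau algebra $A$ of dimension $n$, they produced a $(2-n)$-shifted bi-symplectic
structure on the cobar construction $\tilde R$ of the co-unitalized Koszul dual
coalgebra. Their form is {\it strict}: it is closed on the nose, and contraction with it is
bijective. The algebra $\tilde R$ is obtained from the resolution $R=\Omega(A^{\ac})$
by adjoining one generator of degree $-1$, and this can be done for any quasi-free
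resolution of any algebra. One may therefore ask for which Calabi-Yau algebras their
conclusion holds.

If the form is only required to be closed and non-degenerate up to homotopy, the
question is settled by the work of Yeung \cite{Yeu} and Pridham \cite{Pri}; see also
Brav and Dyckerhoff \cite{BD}. For strict forms, the strongest result we know is due to
Van den Bergh \cite[Theorem B]{VdB}. He proved that a {\it complete} exact Calabi-Yau DG
algebra of dimension at least $3$ is quasi-isomorphic to a completed Ginzburg DG algebra,
which also covers graded algebras. Keller and Liu \cite{KL} gave a relative version,
again in the complete setting, and Karmazyn \cite{Karm} studied superpotentials for
PBW deformations of Koszul algebras. Without completion, Davison \cite{Dav} showed that
superpotential algebras are exact and that the group algebras of closed hyperbolic
manifolds are not. He conjectured that circle bundles do give superpotential algebras
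\cite[Conjecture 7.1.1]{Dav}, and Mistry \cite{Mis} treated mapping tori of finite order
automorphisms of surfaces.

We give a necessary and sufficient condition in the uncompleted setting.
Let $A$ be a non-negatively graded DG algebra with a finitely generated quasi-free
resolution, and let $\eta\in\HH_n(A)$ be a Calabi-Yau volume class. The duality on the
diagonal bimodule defines a class
$$
\sigma(A,\eta)\in\mathrm{coker}\big(L_n(k)\to L_n(\rH_0(A)\otimes\rH_0(A)^{\mathrm{op}})\big),
$$
where $L_n$ is Wall's surgery group for the involution that exchanges the two factors.
Our main result (Theorem \ref{thm:main}) says that for $n\ge5$ the following are equivalent:
\begin{enumerate}
\item for some finitely generated quasi-free resolution $R$ of $A$, the class $\eta$ comes from
a strict $(2-n)$-shifted bi-symplectic structure on $\tilde R$;
\item $(A,\eta)$ is quasi-isomorphic to a Ginzburg DG algebra with a polynomial superpotential;
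\item $\eta$ is exact and $\sigma(A,\eta)=0$.
\end{enumerate}
The implications $(2)\Rightarrow(1)\Rightarrow(3)$ hold for all $n\ge3$.
For $n=3$ we prove that (3) is equivalent to a weaker form of (2), in which the
quasi-isomorphism is replaced by a homological epimorphism (Theorem \ref{thm:three}).
We do not prove any converse for $n=4$.

There are two applications. First, Davison's conjecture holds for aspherical principal
circle bundles of dimension at least $5$ (Theorem \ref{thm:circle}).
Second, for every $n\ge3$ the commutative algebra
$$
k[x_1,\dots,x_n,w]/(x_1^3x_2\cdots x_nw-1-x_1-\cdots-x_n)
$$
is exact Calabi-Yau and of finite type, but $\sigma$ is nonzero for all its volume classes
(Theorem \ref{thm:counter}). So Van den Bergh's theorem fails without completeness,
even over $\mathbb C$.

The proof draws on the Darboux theorems of commutative derived geometry.
Bouaziz and Grojnowski \cite{BG} identified the Witt class of the cotangent complex as the
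obstruction to a Lagrangian fibration, and used algebraic surgery to obtain a local
normal form. Our treatment of the primitive of the symplectic form follows Brav, Bussi
and Joyce \cite{BBJ}. Both normal forms require Zariski localization, which is not
available here. In its place we attach generators, as in Wall's finiteness
theory \cite{Wall}, and apply Ranicki's algebraic surgery \cite{Ran1} to the diagonal bimodule.

In \S\ref{sect:forms} we set up differential forms, and show that a strict bi-symplectic
structure has an exact volume class.

In \S\ref{sect:chains} we attach a chain complex to a quasi-free algebra and prove a
Hurewicz theorem for it. In \S\ref{sect:obstruction} we use this complex to define $\sigma(A,\eta)$.

In \S\ref{sect:main} we prove the main theorems and apply them to representation schemes.

Finally, \S\ref{sect:examples} treats the circle bundles and the hypersurface.

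\begin{convention}
The ground field $k$ has characteristic zero. Differentials have degree $-1$, commutators
are graded, and $R_\natural=R/[R,R]$. DG algebras are unital and need not be augmented.
Apart from the algebras $\tilde R$, they are non-negatively graded. We assume
$\rH_0(A)\neq0$ and $n\ge3$. The degree of a form always means its total degree.
\end{convention}

\section{Noncommutative forms on quasi-free models}\label{sect:forms}

This section relates volume classes to 2-forms. The complexes involved are those of
Ginzburg and Schedler \cite{GS}; they were applied to Calabi-Yau structures in \cite{Yeu}.

\subsection{Extended differential forms}

A DG algebra $(R,\partial)$ is {\it quasi-free} if its underlying graded algebra is a tensor
algebra $TV$. It is {\it finite} if moreover $\dim V<\infty$. We fix a homogeneous basis of $V$
and call its elements generators. A {\it model} of $A$ is a quasi-isomorphism $R\to A$ with $R$
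quasi-free, and $A$ is {\it of finite type} if it has a finite model.

Let $\Omega^\bullet R=T(V\oplus dV)$, where $|dv|=|v|+1$ and $\partial d=-d\partial$, and let
$\DR^\bullet R=(\Omega^\bullet R)_\natural$. Adjoin freely a 1-form $\theta$ of degree $0$ to obtain
$E(R)=\Omega^\bullet R\langle\theta\rangle$. Put $d\theta=0$, and define derivations $b$ and $\epsilon$ by
\begin{gather*}
b(r)=\partial r,\qquad b(dr)=-d\partial r+[r,\theta],\qquad b(\theta)=0,\\
\epsilon(r)=\epsilon(dr)=0,\qquad\epsilon(\theta)=1\qquad(r\in R).
\end{gather*}
On generators one checks that $b^2=0$, that $bd+db=[-,\theta]$, and that $\epsilon$ commutes
with $b$ and $d$. Hence $b$ and $d$ anticommute on $\cE^\bullet(R):=E(R)_\natural$,
where the upper index is the form degree.

The 1-forms of $E(R)$ make up the bimodule $P_R=\Omega^1R\oplus R\theta R$, which is the cone of
the inclusion of the kernel of multiplication into $R\otimes R$.
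Thus $\epsilon:P_R\to R$ is a semi-free resolution. We have
$$
\cE^0(R)=R_\natural,\qquad
\cE^1(R)=R\otimes_{R^e}P_R=R\theta\oplus\bigoplus_vR\,dv,\qquad
\cE^2(R)=(P_R\otimes_{R^e}P_R)_{\Z/2}.
$$
If $R$ is a model of $A$, then $(\cE^1(R),b)$ computes $\HH_\bullet(A)$, the complex
$R_\natural/k$ computes the reduced cyclic homology $\overline{\HC}_\bullet(A)$, and $d$ induces
Connes' operator $\mathsf B$; see \cite{FT}, \cite{BKR} and \cite[\S7.2]{VdB}.

The map $\epsilon:\cE^2(R)\to\cE^1(R)$ is a quasi-isomorphism (cf.\ \cite[Appendix C]{VdB}).
Indeed, the quasi-isomorphisms $\epsilon\otimes1,1\otimes\epsilon:P_R\otimes_RP_R\to P_R$ agree
after composition with $\epsilon$, so they are homotopic. Hence $\Z/2$ acts trivially on the
homology of $P_R\otimes_{R^e}P_R$. We say that a cycle $\omega\in\cE^2(R)$ {\it represents}
the Hochschild class $[\epsilon\omega]$.

A {\it coordinate subalgebra} of $R$ is a DG subalgebra $B$ generated by some of the generators.
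We write $R=B\langle Y\rangle$, where $Y$ is the set of remaining generators.
Setting $\theta$ and $dB$ equal to zero gives a surjection
$$
\pi:\cE^\bullet(R)\longrightarrow\cF^\bullet(R/B):=B\langle Y,dY\rangle_\natural,
$$
and both $b$ and $d$ descend to the target.

\begin{lemma}[Poincar\'e lemma]\label{lem:poincare}
The cohomology of $(\cF^\bullet(R/B),d)$ is $B_\natural$, in form degree $0$.
\end{lemma}

\begin{proof}
Let $h$ be the derivation with $h(dy)=y$ and $h(y)=h(B)=0$. Then $dh+hd$ multiplies a word
by the number of its letters that lie in $Y\cup dY$.
\end{proof}

\subsection{Exact volume classes}

\begin{definition}
Let $A$ be of finite type. A class $\eta\in\HH_n(A)$ is a {\it volume class} if the associated
morphism $\mathrm{RHom}_{A^e}(A,A^e)\to A$ of degree $n$ is a quasi-isomorphism. In that case
$A$ is {\it Calabi-Yau of dimension $n$}. The class $\eta$ is {\it exact} if it lies in the image
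of $\mathsf B:\overline{\HC}_{n-1}(A)\to\HH_n(A)$.
\end{definition}

In \cite{VdB,Dav} exactness is defined with unreduced cyclic homology. That condition implies
ours, and the two agree for augmented algebras. The examples in \S\ref{sect:examples} satisfy both.

\begin{lemma}\label{lem:liouville}
Let $R$ be a model of $A$. A class $\eta\in\HH_n(A)$ is exact if and only if there are
$\lambda\in\cE^1(R)$ of degree $n-1$ and $S\in R_\natural$ of degree $n-3$ such that
$b\lambda=dS$ and $d\lambda$ represents $\eta$.
\end{lemma}

\begin{proof}
Given such a pair, $\xi=\epsilon\lambda$ is a cycle in $R_\natural$, and $\eta=[\epsilon d\lambda]=[d\xi]$.

Conversely, let $\eta=[d\xi]$ for a cycle $\xi\in R_\natural$. For $\alpha\in\DR^1R$ we have
$b\alpha=\partial\alpha+\kappa(\alpha)\theta$, where $\kappa(r\,dv)=(-1)^{|r|}[r,v]$. The sequence
$$
R_\natural\xrightarrow{\ d\ }\DR^1R\xrightarrow{\ \kappa\ }R\longrightarrow R_\natural
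$$
is exact: on words of length $l\geq1$ its maps are, up to sign, the norm of $\Z/l$,
the identity minus the rotation, and the projection to coinvariants. Lift $\xi$ to $a\in R$,
choose $\alpha$ with $\kappa(\alpha)=-\partial a$, and put $\lambda=a\theta+\alpha$.
Then $\epsilon\lambda=\xi$ and $b\lambda=\partial\alpha$. From $b^2\lambda=0$ we get
$\kappa(\partial\alpha)=0$, so $\partial\alpha=dS$ for some $S$.
\end{proof}

\subsection{The algebra $\tilde R$}

For a finite quasi-free $R$, let $\tilde R=R\langle t\rangle$ with
$$
|t|=-1,\qquad\tilde\partial t=t^2,\qquad\tilde\partial r=\partial r+[t,r]\quad(r\in R).
$$
If $R=\Omega(A^{\ac})$, this is the algebra $\Omega(\tilde A^{\ac})$ of \cite{CE}, with $t$
the generator coming from $A^{\ac}_0$.

\begin{definition}
A {\it strict $(2-n)$-shifted bi-symplectic structure} on $\tilde R$ is a form
$\omega\in\DR^2\tilde R$ of degree $n$ such that $d\omega=\tilde\partial\omega=0$ and the reduced
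contraction $\mathbb D\mathrm{er}\,\tilde R\to\Omega^1\tilde R$ with $\omega$ is bijective.
\end{definition}

The last condition says that the matrix of $\omega$ in the basis $dt,dv$ is invertible over
$\tilde R^e$. This is the non-degeneracy condition of \cite{CBEG}. The definition in \cite{CE}
asks only for a quasi-isomorphism, but their proof establishes bijectivity.

\begin{lemma}\label{lem:cartan}
Identify $\theta$ with $dt$. Then $(\cE^p(R),b)$ is a subcomplex of $(\DR^p\tilde R,\tilde\partial)$,
and setting $t=0$ while keeping $\theta$ is a retraction onto it. The quotient is acyclic for
$p\ge1$, and has homology only in negative degrees for $p=0$.
\end{lemma}

\begin{proof}
We have $\Omega^\bullet\tilde R=E(R)\langle t\rangle$. Extend $b$ by $b(t)=-t^2$. Evaluating on
$r,dr,\theta$ and $t$ gives $\tilde\partial=b+[t,-]$. Hence $\tilde\partial=b$ on $\DR^\bullet\tilde R$,
which proves the first sentence.

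The quotient is spanned by the cyclic words containing $t$. Filter it by the number $s$ of
maximal blocks free of $t$. The piece $s=0$ consists of 0-forms of negative degree. The piece $s\ge1$ is
$\big((E(R)/k\otimes tk[t])^{\otimes s}\big)_{\Z/s}$, which is acyclic because $tk[t]$ is.
\end{proof}

For a strict structure $\omega$, let $\eta_\omega$ be the class represented by $\omega|_{t=0}$.
The matrix of $\omega|_{t=0}$ is invertible over $R^e$, so $\eta_\omega$ is a volume class.

\begin{proposition}\label{prop:exact}
The class $\eta_\omega$ is exact.
\end{proposition}

\begin{proof}
By the Poincar\'e lemma for the free graded algebra $\tilde R$, we can write $\omega=d\lambda$ and
$\tilde\partial\lambda=dS$, and then $\tilde\partial S\in k$. So $S$ is a cycle modulo $\cE^0(R)$,
of degree $n-3\ge0$. Lemma \ref{lem:cartan} gives $S=S'+\tilde\partial g$ with $S'\in\cE^0(R)$.
Now $\tilde\partial(\lambda+dg)=dS'$, and the same lemma gives $\lambda+dg=\lambda'+\tilde\partial\mu$
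with $\lambda'\in\cE^1(R)$. Thus $b\lambda'=dS'$ and $\omega=d\lambda'-\tilde\partial d\mu$,
and Lemma \ref{lem:liouville} applies.
\end{proof}

\subsection{Ginzburg DG algebras}

\begin{definition}\label{def:ginzburg}
A {\it Ginzburg DG algebra} of dimension $n$ is a finite quasi-free algebra
$\Gamma=T(V\oplus kz)$, with $V$ in degrees $0,\dots,n-2$ and $|z|=n-1$, together with a
non-degenerate constant form $\omega_V=\sum c_{ij}\,dv_i\,dv_j$ of degree $n$ such that
$$
\omega_\Gamma:=dz\,\theta+\omega_V
$$
satisfies $b\omega_\Gamma=0$. We write $\eta_\Gamma=[dz]$ for the class that $\omega_\Gamma$ represents.
\end{definition}

This is the usual notion for a graded quiver with one vertex (\cite[\S3.6]{Gin}, \cite[\S10]{VdB}),
without completion. Indeed, $\partial$ preserves $TV$ for degree reasons, and $b\omega_\Gamma=0$
amounts to the two equations
$$
\partial z=-\sum(-1)^{|v_i|}c_{ij}[v_i,v_j],\qquad\partial\omega_V=0.
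$$
By the Poincar\'e lemma, the second says that $\partial=\{W,-\}$ on $TV$ for a superpotential
$W\in(TV)_\natural$ of degree $n-3$. When $n=3$, the algebra $\rH_0(\Gamma)$ is the Jacobi algebra of $W$.

By Lemma \ref{lem:cartan}, $\omega_\Gamma$ is a strict $(2-n)$-shifted bi-symplectic structure on $\tilde\Gamma$.

\section{The chain complex of a quasi-free algebra}\label{sect:chains}

The results of this section are algebraic versions of standard facts on CW complexes \cite{Wall}.
Commutative versions appear in \cite[\S1]{BG}.

Put $\bar A=\rH_0(A)$ and $\Lambda=\bar A\otimes\bar A^{\mathrm{op}}$. For a quasi-free algebra $B$
with a map to $A$, let
$$
C(B):=\bar A\otimes_BP_B\otimes_B\bar A.
$$
This is a complex of free $\Lambda$-modules, with basis $\theta$ and the $dv$. It computes
$\bar A\otimes^{\mathrm L}_B\bar A$, so $C$ takes quasi-isomorphisms to homotopy equivalences.
Below, relative homology means the homology of the mapping cone.

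\begin{lemma}\label{lem:hurewicz}
Let $f:B\to R$ be a map from a quasi-free algebra to a model of $A$.
\begin{enumerate}
\item Suppose that $\rH_0(f)$ is bijective and that $\rH_i(R,B)=0$ for $i<s$, where $s\ge1$.
Then $\rH_i(C(R),C(B))=0$ for $i\le s$, and $d$ induces
$\rH_s(R,B)\cong\rH_{s+1}(C(R),C(B))$. In particular, if $\rH_0(f)$ is bijective and $C(f)$ is a
quasi-isomorphism, then $f$ is a quasi-isomorphism.
\item Suppose that $\rH_0(f)$ is surjective with kernel $I$ and that $C(f)$ is a quasi-isomorphism.
Then $I=I^2$, and $A\otimes_B^{\mathrm L}A\to A$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $s=1$ in (2). By adjoining generators to $B$ so as to kill the relative homology, we may
replace $R$ by $B\langle Y\rangle$ with $Y$ in degrees $\ge s$. Then $C(R)/C(B)$ is free on $dY$,
and its homology in degree $s+1$ is $\Lambda\,dY_s/\Lambda\,b(dY_{s+1})$.

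(1) In degree $s$ the complex $R/B$ is $B_0Y_sB_0$. Its boundaries come from $B_1Y_sB_0$,
$B_0Y_sB_1$, $B_0Y_{s+1}B_0$ and, if $s=1$, from $B_0Y_1B_0Y_1B_0$. Dividing by the first two kinds
gives the free $\Lambda$-module on $Y_s$. The last kind then vanishes, since
$\partial Y_1\subset\partial B_1$. The third kind imposes the relations $b(dY_{s+1})$.

(2) The ideal $I$ is generated by $\partial Y_1$, so $dy\mapsto\partial y$ defines a surjection
$\Lambda\,dY_1\to I/I^2$. It kills $b(dY_2)$ because $\partial^2=0$. Hence $I/I^2=0$.
The kernel of $R\otimes_BR\to R$ is, up to a shift, the semi-free bimodule on $dY$.
It is bounded below and its reduction $C(R)/C(B)$ is acyclic, so it has no lowest nonzero
homology group.
\end{proof}

A map $B\to A$ with the last property in (2) is called a {\it homological epimorphism}.
By a {\it finite complex} we mean a bounded complex of finitely generated free modules.
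We shall twice use the following fact: if a finite complex lies in degrees $\le m$ and has no
homology below degree $m$, then its $m$-th homology is finitely generated and stably free.

\begin{proposition}\label{prop:finite}
Let $A$ be a finitely presented algebra in degree $0$ that has a bimodule resolution by a finite
complex. Then $A$ is of finite type.
\end{proposition}

\begin{proof}
Let $R$ be any model. Then $C(R)$ is homotopy equivalent to a finite complex, say in degrees $\le l$.
Suppose that $f:B\to R$ is given, with $B$ finite and generated in degrees $<s$, and that
$\rH_i(R,B)=0$ for $i<s$. A finite presentation provides this for $s=2$.
By Lemma \ref{lem:hurewicz}, $K=\rH_s(R,B)$ is the lowest homology of a finite complex, so it is
finitely generated. Killing it with finitely many generators of degree $s$ takes us from $s$ to $s+1$.

Once $s\ge l$, the cone of $C(f)$ is equivalent to a finite complex in degrees $\le s+1$, so $K$ is
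stably free. Make it free by adjoining to $B$ finitely many cycles of degree $s-1$ that map to zero.
Then kill a basis of $K$. Now $C(f)$ is a quasi-isomorphism, and so is $f$.
\end{proof}

\section{The surgery obstruction}\label{sect:obstruction}

Here we recall the facts from $L$-theory that we need, define $\sigma(A,\eta)$, and show that
a strict bi-symplectic structure forces it to vanish.

\subsection{Poincar\'e complexes}

Our references are \cite{Ran1} and \cite[\S1]{Ran3}. Since $2$ is invertible, symmetric and
quadratic structures coincide, and no higher homotopies are needed.

Let $\Lambda$ be a $k$-algebra with a $k$-linear involution. For a finite complex $C$, let
$\Sym C=(C\otimes_\Lambda C)_{\Z/2}$, which we identify with the symmetric tensors. A cycle
$\varphi\in(\Sym C)_n$ gives a chain map $\varphi^\sharp:C^{n-*}\to C$. The pair $(C,\varphi)$ is a
{\it Poincar\'e complex} if $\varphi^\sharp$ is a homotopy equivalence.

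Let $j:C\to D$ be a map to a finite complex, with homotopy fibre $\fib(j)_i=C_i\oplus D_{i+1}$.
A chain $\psi\in(\Sym D)_{n+1}$ with boundary $j_*\varphi$ gives a chain map
$$
(\varphi^\sharp j^*,\pm\psi^\sharp):D^{n-*}\longrightarrow\fib(j).
$$
If this is a homotopy equivalence, we say that {\it $j$ bounds $\varphi$ with filling $\psi$}.
The condition depends only on the class of $(\varphi,\psi)$ in the homology of the cone of
$\Sym C\to\Sym D$. So whether $j$ bounds $\varphi$ depends only on the homotopy class of $j$ and the
homology class of $\varphi$, and is invariant under homotopy equivalences of $C$ and $D$.

The group $L_n(\Lambda)=L^h_n(\Lambda)$ is the cobordism group of Poincar\'e complexes. The class of
$(C,\varphi)$ is zero exactly when some $j$ bounds $\varphi$. The group $L_n(k)$ is the Witt group of
$k$ if $4\mid n$, and is zero otherwise. We write $\bar L_n(\Lambda)$ for the cokernel of
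$L_n(k)\to L_n(\Lambda)$. Two further results will be used.

\begin{enumerate}
\item[(L1)] (Karoubi \cite{Kar}; see also \cite{CR}.) If $\bar s=s$, then
$L_n(\Lambda)\to L_n(\Lambda[s])$ is bijective. It follows that $\bar L_n(\Lambda)=0$ whenever
$\Lambda=k\oplus\Lambda_1\oplus\Lambda_2\oplus\cdots$ is graded compatibly with the involution:
compose $\sum a_i\mapsto\sum a_is^i$ with evaluation at $s=0$ and at $s=1$.
\item[(L2)] (The Shaneson-Novikov-Ranicki splitting; see \cite{Ran2}.) If $\bar v=v^{-1}$, then the
product with the Poincar\'e complex of the circle is a split injection
$L^p_m(\Lambda)\to L_{m+1}(\Lambda[v^{\pm1}])$. Here $L^p$ is defined with projective modules.
It equals $L$ when all finitely generated projective modules are stably free.
\end{enumerate}

From now on, $N=\lceil n/2\rceil$. The next lemma is surgery below the middle dimension.

\begin{lemma}\label{lem:surgery}
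If $(C,\varphi)$ is zero in $L_n(\Lambda)$, then $\varphi$ is bounded by a map $C\to D$ with
$D_i=0$ for $i<N$.
\end{lemma}

\begin{proof}
By \cite[Propositions 3.4 and 4.1]{Ran1}, a null-cobordism is equivalent to the map
$\partial T\to T^{n+1-*}$ associated with an $(n+1)$-dimensional symmetric complex $T$, and algebraic
surgery on $T$ preserves the homotopy type of the Poincar\'e complex $\partial T$.
(See \cite[\S1]{Ran3} for complexes in arbitrary degrees.)

Put $e=n+1-N\geq N$ and $Q=T/T_{\le e}$. Since $(\Sym Q)_{n+1}=0$, we can do surgery on $T\to Q$.
The result $T'$ has $\fib(T\to Q)\simeq T_{\le e}$ as a subcomplex. The quotient is $Q^{n+2-*}$,
which lies in degrees $\le N$. So $T'$ is equivalent to a finite complex in degrees $\le e$, and
$T'^{\,n+1-*}$ to one in degrees $\ge N$.
\end{proof}

\subsection{The class of a Calabi-Yau algebra}

Give $\Lambda=\bar A\otimes\bar A^{\mathrm{op}}$ the involution $a\otimes a'\mapsto a'\otimes a$.
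Let $R$ be a finite model of $A$, and represent a volume class $\eta$ by a cycle in $\cE^2(R)$.
Reduction of coefficients along $R\to\bar A$ sends this cycle to some $\varphi\in\Sym C(R)$,
and $(C(R),\varphi)$ is a Poincar\'e complex.

\begin{definition}
The {\it surgery obstruction} $\sigma(A,\eta)\in\bar L_n(\Lambda)$ is the class of $(C(R),\varphi)$.
\end{definition}

Any two models are related by a quasi-isomorphism that commutes up to homotopy with the maps to $A$,
so $\sigma(A,\eta)$ is independent of the choices. If $A$ lies in degree $0$, then $C(R)$ may be
replaced by any finite complex $C$ resolving the bimodule $A$, and in this case
$\rH_n(\Sym C)\cong\HH_n(A)$.

\begin{proposition}\label{prop:necessary}
If $R$ is a finite model of $A$ and $\omega$ is a strict $(2-n)$-shifted bi-symplectic structure
on $\tilde R$, then $\sigma(A,\eta_\omega)=0$.
\end{proposition}

\begin{proof}
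Let $C=C(R)$, and let $\varphi$ be the image of $\omega|_{t=0}$. Then $\varphi^\sharp$ is an
isomorphism of complexes. Let $M=C_{n/2}$, placed in degree $n/2$, and let $\varphi_M$ be the
component of $\varphi$ in $\Sym M$. Both are zero if $n$ is odd. The sum map
$j:C\oplus M\to D=C/C_{<n/2}$ is onto and kills $\varphi-\varphi_M$. Its kernel projects
isomorphically onto $C_{\le n/2}$, and $\varphi^\sharp$ maps $D^{n-*}$ isomorphically onto
$C_{\le n/2}$. So $j$ bounds $\varphi-\varphi_M$ with filling $0$, and $\sigma$ is the class of
$(M,\varphi_M)$.

Set all generators of $\tilde R$ of nonzero degree equal to zero in the matrix of $\omega$.
The middle block of the result is a non-degenerate form over $R_0^e$ lifting $\varphi_M$.
The free algebra $R_0$ is graded by word length, so $\bar L_n(R_0^e)=0$ by (L1).
\end{proof}

\section{Existence of the shifted bi-symplectic structure}\label{sect:main}

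This section proves the converse of Propositions \ref{prop:exact} and \ref{prop:necessary}.
In \S\S\ref{sub:lagrangian}--\ref{sub:construction} we assume that $A$ is of finite type,
that $\eta\in\HH_n(A)$ is an exact volume class with $\sigma(A,\eta)=0$, and that $n=3$ or $n\ge5$.

The class of $(C(R),\varphi)$ then comes from $L_n(k)$. So it is the class of a free module $U$
in degree $N$, with basis $e_l$ and form $q=\sum q_le_le_l$, where $q_l\in k^\times$.
We take $U=0$ unless $4\mid n$.

\subsection{A Lagrangian subalgebra}\label{sub:lagrangian}

For a homogeneous element $r$ of a model $R$, the {\it expansion at $r$} is
$$
R\langle w,w'\rangle,\qquad|w|=|r|,\qquad\partial w=\partial r,\qquad\partial w'=w-r.
$$
It is the free product of $R$ with the tensor algebra of an acyclic complex, and it retracts onto
$R$ by $w\mapsto r$, $w'\mapsto0$. Hence it is again a model.

\begin{lemma}\label{lem:lagrangian}
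There are a finite model $R$ and coordinate subalgebras $B\subset B'=B\langle u_l\rangle\subset R$,
with $|u_l|=N-1$, such that:
\begin{enumerate}
\item the generators of $B$ have degree $\le N-1$, and the other generators of $R$ have degree $\ge N-1$;
\item the map $j:C(R)\oplus U\to C(R)/C(B)$, given by the projection and by $e_l\mapsto du_l$,
bounds $\varphi-q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with any finite model $R$, and write $C=C(R)$. By Lemma \ref{lem:surgery}, some
$j=(j_C,j_U):C\oplus U\to D$ with $D$ in degrees $\ge N$ bounds $\varphi-q$.

An expansion at $0\in R_{N-2}$ adds to $C$ a contractible summand $\Lambda\,dw'\to\Lambda\,dw$ in
degrees $N$ and $N-1$. We may extend $j_C$ by sending $dw'$ to any element of $D_N$, and the
extension still bounds. Thus we may assume that $C_N\to D_N$ is onto.

The map $j_C$ factors through $\bar C=C/C_{<N}$. Let $M=\fib(\bar C\to D)$. By the surjectivity
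just arranged, $M$ has no homology below degree $N$. On the other hand, $\fib(j)\simeq D^{n-*}$,
which lies in degrees $\le N$. The identities
$$
\fib(j)/\fib(j_C)=U,\qquad\fib(j_C)/C_{<N}=M
$$
then show that $\fib(j_C)$ and $M$ are equivalent to finite complexes in degrees $\le N$.
Hence $K=\rH_N(M)$ is the only homology of $M$, and it is stably free. A further expansion at
$0\in R_{N-2}$, with $j_C(dw')=0$, adds a copy of $\Lambda$ to $K$. So we may assume that $K$ is free.

Represent a basis of $K$ by cycles of $M$, and let $c_i\in C_N$ be their first components.
These cycles define an equivalence $K\to M$, with $K$ placed in degree $N$. Therefore $\bar C\to D$
extends to a homotopy equivalence
\begin{equation}\label{eq:cone}
\mathrm{cone}\big(K\xrightarrow{(c_i)}\bar C\big)\longrightarrow D.
\end{equation}

The map $d:R_{N-1}\to C_N$ is onto, because it sends $ava'$ to $a\,dv\,a'$ for $a,a'\in R_0$ and
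$|v|=N-1\geq1$. Choose $r_i\in R_{N-1}$ with $dr_i=c_i$. Let $R'=R\langle w_i,w_i'\rangle$ be the
expansion at the $r_i$, and let $B$ be generated by the $w_i$ and the generators of $R$ of degree
$\le N-2$. This is a DG subalgebra, since $|\partial w_i|=N-2$. We have
$$
C(R')/C(B)=\bar C\oplus\bigoplus_i\Lambda\,dw_i',\qquad b(dw_i')=c_i,
$$
which is the cone in \eqref{eq:cone}. So we may replace $R$ by $R'$, and $j_C$ by the projection
$C(R')\to C(R')/C(B)$.

Finally, write $j_U(e_l)=ds_l$ with $s_l$ of degree $N-1$, and expand at the $s_l$, with new
generators $u_l,u_l'$. Then $\partial u_l\in B$, and the $du_l'$ give a homotopy from $j_U$ to
the map $e_l\mapsto du_l$.
\end{proof}

\subsection{The Liouville form}

Fix $B\subset B'\subset R$ as in Lemma \ref{lem:lagrangian}. Let $x_i$ be the generators of $B$, and put
$$
D=C(R)/C(B),\qquad\lambda_q=\sum_lq_l\,u_l\,du_l.
$$

\begin{lemma}\label{lem:normal}
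The pair $(\lambda,S)$ of Lemma \ref{lem:liouville} can be chosen so that $S\in B'_\natural$,
$$
\lambda=\lambda_q+a\theta+\sum_ia_i\,dx_i\qquad(a,a_i\in R),
$$
and $j$ bounds $\varphi-q$ with filling $0$, where $\varphi$ is the image of $d\lambda$.
\end{lemma}

\begin{proof}
Take any pair $(\lambda,S)$ and a filling $\psi$ for the corresponding $\varphi-q$.
Write $R=B\langle Y\rangle$ and $\cF^p=\cF^p(R/B)$. Each $dy$ has degree $\ge N$, so $\cF^p$ is zero
in degrees $<pN$. Reduction of coefficients gives a surjection $\rho:\cF^2\to\Sym D$.
The element $\alpha=\pi d(\lambda-\lambda_q)$ satisfies $\rho\alpha=b\psi$.

We claim that $\psi$ has a lift $\nu\in\cF^2$ with $b\nu=\alpha$. For any lift $\nu$, the
difference $\alpha-b\nu$ lies in $\ker\rho$ and has degree $n$. If $n$ is odd, it is zero since $n<2N$.
If $n=2N$, it is a sum of terms $(\partial r)\,dy\,r'\,dy'$ with $r\in R_1$, $r'\in R_0$ and
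$|dy|=|dy'|=N$. Such a term is the boundary of $r\,dy\,r'\,dy'\in\ker\rho$, so we can correct $\nu$.

Our assumption on $n$ gives
\begin{equation}\label{eq:range}
3N>n+2.
\end{equation}
The form $d\nu\in\cF^3$ has degree $n+2$, so it vanishes. By Lemma \ref{lem:poincare},
$\nu=\pi d\mu$ for some $\mu\in\cE^1(R)$. Replace $\lambda$ by $\lambda+b\mu$. This subtracts
$b\,d\mu$ from $d\lambda$, and the image of $d\mu$ in $\Sym D$ is $\psi$. Hence the new cycle
$\varphi-q$ has filling $0$, and now $\pi d(\lambda-\lambda_q)=0$.

By Lemma \ref{lem:poincare} again, $\pi(\lambda-\lambda_q)=\pi dg$ for some $g\in R_\natural$.
Replace $(\lambda,S)$ by $(\lambda-dg,S+\partial g)$. This leaves $d\lambda$ unchanged and gives
$\pi(\lambda-\lambda_q)=0$, which is the required shape of $\lambda$.

In particular $\lambda$ vanishes in $\cF^1(R/B')$, and therefore so does $dS=b\lambda$.
Lemma \ref{lem:poincare} for $B'$ shows that $S\in B'_\natural$.
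\end{proof}

\subsection{Construction of the Ginzburg model}\label{sub:construction}

We now replace the coefficients $a$ and $a_i$ by free variables. For $U=0$ this is Keller's
construction of the deformed Calabi-Yau completion of $B$ \cite{Kel}.

\begin{proposition}\label{prop:construction}
There are a Ginzburg DG algebra $\Gamma$ of dimension $n$ and a map $f:\Gamma\to R$ such that
$f_*\eta_\Gamma=\eta$, the map $C(f)$ is a homotopy equivalence, and $\rH_0(f)$ is surjective.
If $n\ge5$, then $\rH_0(f)$ is bijective.
\end{proposition}

\begin{proof}
With $(\lambda,S)$ as in Lemma \ref{lem:normal}, put
\begin{equation}\label{eq:beta}
\beta=dS-b\lambda_q=b\Big(a\theta+\sum a_i\,dx_i\Big).
\end{equation}
The first expression shows that $\beta\in\cE^1(B')$. The second shows that $\beta$ is a cycle and
involves only $\theta$ and the $dx_i$. So $\beta$ is a cycle in $B'\otimes_{B^e}P_B$.

Let $\Gamma=B'\langle x_i^*,z\rangle$ with $|x_i^*|=n-2-|x_i|$ and $|z|=n-1$. These degrees are
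non-negative because $N-1\le n-2$. Consider
$$
\lambda_0=z\theta+\sum x_i^*\,dx_i\ \in\ \Gamma\otimes_{B^e}P_B=\Gamma\theta\oplus\bigoplus_i\Gamma\,dx_i.
$$
Extend $\partial$ from $B'$ to a derivation of $\Gamma$ by requiring $b\lambda_0=\beta$, that is,
\begin{equation}\label{eq:differential}
(\partial z)\theta+\sum(\partial x_i^*)\,dx_i=\beta-\sum(-1)^{|x_i^*|}x_i^*\,b(dx_i).
\end{equation}
Then $(\partial^2z)\theta+\sum(\partial^2x_i^*)\,dx_i=b^2\lambda_0=b\beta=0$, so $\partial^2=0$.
Moreover $b(\lambda_0+\lambda_q)=dS$, so
$$
\omega_\Gamma=d(\lambda_0+\lambda_q)=dz\,\theta+\sum_i dx_i^*\,dx_i+\sum_l q_l\,du_l\,du_l
$$
is a $b$-cycle. Thus $\Gamma$ is a Ginzburg DG algebra.

Let $f$ be the identity on $B'$, and put $f(z)=a$ and $f(x_i^*)=a_i$. Applying $f$ to
\eqref{eq:differential} and comparing coefficients with \eqref{eq:beta} shows that $f$ commutes with
$\partial$. Since $f(\omega_\Gamma)=d\lambda$, we have $f_*\eta_\Gamma=\eta$.

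Let $D_\Gamma=C(\Gamma)/C(B)$, and let $\bar f:D_\Gamma\to D$ be induced by $f$. The map $j$ is onto,
and its kernel projects isomorphically onto $C(B')$. Since $j$ bounds $\varphi-q$ with filling $0$,
the map $\varphi^\sharp$ restricts to a homotopy equivalence $D^{n-*}\to C(B')$. As $\varphi$ is the
image of $\omega_\Gamma$, this equivalence factors as
$$
D^{n-*}\xrightarrow{\ \bar f^*\ }D_\Gamma^{n-*}\xrightarrow{\ \omega_\Gamma^\sharp\ }C(B').
$$
The second arrow is an isomorphism, because $\omega_\Gamma$ pairs the basis $dz,dx_i^*,du_l$ of
$D_\Gamma$ with the basis $\theta,dx_i,du_l$ of $C(B')$. So $\bar f$ is a homotopy equivalence.
As $C(f)$ is the identity on $C(B)$, it is a homotopy equivalence too.

Since $B_0=R_0$, the map $\rH_0(f)$ is onto. Now let $n\ge5$. Then $N\ge3$, so $B_1=R_1$ and
$\rH_0(B)=\rH_0(R)$. Also $|x_i^*|\ge n-1-N\ge1$, so $\Gamma_0=B_0$. Thus $\rH_0(B)\to\rH_0(\Gamma)$
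is onto and its composite with $\rH_0(f)$ is bijective. Hence $\rH_0(f)$ is bijective.
\end{proof}

\subsection{The main theorems}

\begin{theorem}\label{thm:main}
Let $A$ be a non-negatively graded DG algebra of finite type with a volume class
$\eta\in\HH_n(A)$. If $n\ge5$, the following are equivalent:
\begin{enumerate}
\item $A$ has a finite model $R$ such that $\tilde R$ carries a strict $(2-n)$-shifted
bi-symplectic structure $\omega$ with $\eta_\omega=\eta$;
\item there is a quasi-isomorphism $\Gamma\to A$ from a Ginzburg DG algebra of dimension $n$
that takes $\eta_\Gamma$ to $\eta$;
\item $\eta$ is exact and $\sigma(A,\eta)=0$.
\end{enumerate}
The implications $(2)\Rightarrow(1)\Rightarrow(3)$ hold for all $n\ge3$.
\end{theorem}

\begin{proof}
For $(2)\Rightarrow(1)$, take $\omega=\omega_\Gamma$. Propositions \ref{prop:exact} and
\ref{prop:necessary} give $(1)\Rightarrow(3)$. Proposition \ref{prop:construction} and
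Lemma \ref{lem:hurewicz}(1) give $(3)\Rightarrow(2)$.
\end{proof}

\begin{theorem}\label{thm:three}
Let $A$ and $\eta$ be as above, with $n=3$. Then condition $(3)$ holds if and only if there is a
homological epimorphism $f:\Gamma\to A$ from a Ginzburg DG algebra of dimension $3$ such that
$\rH_0(f)$ is surjective and $f_*\eta_\Gamma=\eta$. In that case $\rH_0(A)$ is the quotient of a
Jacobi algebra by an idempotent ideal.
\end{theorem}

\begin{proof}
If (3) holds, apply Proposition \ref{prop:construction} and Lemma \ref{lem:hurewicz}(2).
Conversely, given $f$, the class $\eta$ is exact because $\eta_\Gamma$ is. The map
$\bar A\otimes_\Gamma^{\mathrm L}\bar A\to\bar A\otimes^{\mathrm L}_A\bar A$ is a quasi-isomorphism,
so $\sigma(A,\eta)$ is the image of $\sigma(\Gamma,\eta_\Gamma)=0$.
\end{proof}

\begin{remark}
For $n=4$ the inequality \eqref{eq:range} fails, and we do not know whether (3) implies (1).
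For $n=3$ we do not know whether the idempotent ideal can always be made zero.
\end{remark}

\begin{remark}
If $\rH_0(A)$ admits a connected grading, then $\sigma=0$ by (L1), so exactness is the only condition.
For a connected graded algebra in homological degree $0$, exactness is automatic as well
\cite[Theorem 4.1.13]{Lod}. This is why no obstruction appears in the Koszul case of \cite{CE}.
\end{remark}

As in \cite[\S5]{CE}, these results pass to the representation schemes of \cite{BKR}.

\begin{corollary}
Suppose that $\eta$ is exact and $\sigma(A,\eta)=0$.
\begin{enumerate}
\item If $n\ge5$, then $A$ has a finite model $R$ such that every $\Rep_m(\tilde R)$ carries a
$(2-n)$-shifted symplectic form with constant coefficients.
\item If $n=3$, then there is a single potential $W\in k\langle x_1,\dots,x_g\rangle_\natural$ such
that, for every $m$, the scheme $\Rep_m(\rH_0(A))$ is open and closed in the critical locus of
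$\mathrm{Tr}\,W$ on $\mathrm{Mat}_m^g$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Take $R=\Gamma$. The form $\mathrm{Tr}\,\omega_\Gamma$ is closed under both differentials, and it is
constant and non-degenerate in the matrix entries of the generators.

(2) The critical locus is $\Rep_m(\rH_0(\Gamma))$. In it, $\Rep_m(\rH_0(A))$ is cut out by the matrix
entries of the elements of an idempotent ideal. These entries generate an idempotent ideal in a
commutative Noetherian ring, and such an ideal is generated by an idempotent element.
\end{proof}

\section{Examples: Circle bundles and an affine hypersurface}\label{sect:examples}

We conclude by computing the obstruction for two families of algebras concentrated in degree zero.

\subsection{Circle bundles}

\begin{theorem}\label{thm:circle}
Let $M$ be a closed connected oriented aspherical manifold of dimension $n\geq3$, with a smooth circle
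action in which $-1$ acts freely. Then $A=k[\pi_1(M)]$ is of finite type and has an exact volume
class $\eta$ with $\sigma(A,\eta)=0$. In particular, if $n\ge5$, then $A$ is quasi-isomorphic to
a Ginzburg DG algebra.
\end{theorem}

The hypothesis holds for every principal circle bundle over a closed connected oriented aspherical manifold.

\begin{proof}
Let $G=\pi_1(M)$, and let $\tau:M\to M$ be the action of $-1$. The action of $\mathbb R/\Z$ lifts
to a flow on the universal cover $\tilde M$ that commutes with $G$. Let $\zeta$ be its map at time
$1/2$. Then $\gamma=\zeta^2$ is a central element of $G$. It has infinite order, because $\zeta$ is a
nontrivial element of the torsion-free group $\pi_1(M/\tau)$.

A generic section of the real line bundle on $M/\tau$ associated with $M\to M/\tau$ gives a
function $h$ on $M$ with $h\tau=-h$ and with $0$ as a regular value. Let $M_\pm=\{\pm h\ge0\}$, with
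preimages $\tilde M_\pm\subset\tilde M$. Triangulate $M$ so that $M_\pm$ are subcomplexes.

The map $k[G]\to\Lambda$, $g\mapsto g\otimes g^{-1}$, respects the involutions, where
$\bar g=g^{-1}$. It makes $\Lambda$ a free $k[G]$-module with $\Lambda\otimes_{k[G]}k=A$. So
$C=\Lambda\otimes_{k[G]}C_*(\tilde M;k)$ is a finite complex resolving $A$, and $A$ is of finite type
by Proposition \ref{prop:finite}. Let $C_+\subset C$ be the subcomplex given by $\tilde M_+$, and
put $D=C/C_+$.

The space $Z=(\tilde M\times\tilde M)/G$ has the cellular involution $T(p,p')=(p',\gamma p)$.
The chain map
$$
C_*(Z;k)\longrightarrow C\otimes_\Lambda C,\qquad c\times c'\longmapsto c\otimes(1\otimes\gamma)c',
$$
carries $T$ to the flip, because $\gamma\otimes1=(1\otimes\gamma)(\gamma\otimes\gamma^{-1})$.
Define $\Delta:M\to Z$ by $p\mapsto(p,\zeta p)$. Then $T\Delta=\Delta\tau$. Since $\zeta$ exchanges
$\tilde M_+$ and $\tilde M_-$, the image of $\Delta$ lies in the $T$-invariant subcomplex
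$$
Z_+=(\tilde M_+\times\tilde M\cup\tilde M\times\tilde M_+)/G.
$$
As $\tau$ preserves the orientation, $\Delta_*[M]\in\rH_n(Z_+;k)$ is $T$-invariant. Represent it by an
invariant cellular cycle, and let $\varphi\in\Sym C$ be the image of that cycle.

Up to a central unit and the equivalence induced by $\zeta$, the map $\varphi^\sharp$ is Poincar\'e
duality for $M$. So $\varphi$ defines a volume class $\eta$. By construction $\varphi$ maps to zero
in $\Sym D$. The resulting map $D^{n-*}\to C_+$ is determined by the image of $\varphi$ in
$D\otimes_\Lambda C_+$, which represents $\Delta_*[M_-,\partial M_-]$. Hence, up to the same unit, it
is induced by the composite
$$
C^{n-*}(\tilde M,\tilde M_+)=C^{n-*}(\tilde M_-,\partial\tilde M_-)
\longrightarrow C_*(\tilde M_-)\xrightarrow{\ \zeta\ }C_*(\tilde M_+),
$$
where duals are taken over $k[G]$ and the first arrow is Poincar\'e-Lefschetz duality.
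Thus $C\to D$ bounds $\varphi$, and $\sigma(A,\eta)=0$.

It remains to prove exactness. Connes' exact sequence for $k[G]$ splits over the conjugacy classes
of $G$, and $\eta$ lies in the summand of $\gamma$. By Burghelea \cite{Bur}, the summand of
$\HC_n(k[G])$ belonging to a central element $\gamma$ of infinite order is
$\rH_n(G/\langle\gamma\rangle;k)$. The Borel construction of the circle action is a classifying space
for $G/\langle\gamma\rangle$. All stabilizers are finite, so this homology group is
$\rH_n(M/S^1;k)=0$. Therefore $\eta$ lies in the image of $\mathsf B$.
\end{proof}

\subsection{An exact Calabi-Yau algebra with nonzero obstruction}

Put $m=x_1^3x_2\cdots x_n$ and $\ell=1+x_1+\cdots+x_n$.

\begin{theorem}\label{thm:counter}
Let $n\ge3$ and $A=k[x_1,\dots,x_n,w]/(mw-\ell)$. Then $A$ is a Calabi-Yau algebra of dimension $n$
and of finite type. Every volume class $\eta$ of $A$ is exact and has $\sigma(A,\eta)\ne0$.
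Consequently $A$ is not quasi-isomorphic to a Ginzburg DG algebra, and for no finite model $R$ does
$\tilde R$ carry a strict $(2-n)$-shifted bi-symplectic structure.
\end{theorem}

\begin{proof}
{\it The volume classes.} Let $X=\mathrm{Spec}\,A$ and $F=mw-\ell$, an irreducible polynomial.
If $\partial F/\partial w=m$ vanishes at a point, then some $x_i$ vanishes there, and
$\partial F/\partial x_j=-1$ for $j\ne i$. So $X$ is smooth, and the residue form
$$
\eta=\frac{dx_1\wedge\cdots\wedge dx_n}{m}=x_1^{-2}\,\eta_0,\qquad
\eta_0=\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_n}{x_n},
$$
is regular and nowhere zero on $X$. Under the Hochschild-Kostant-Rosenberg isomorphism, the volume
classes are the multiples of $\eta$ by units, and $\mathsf B$ is the de Rham differential.

Each divisor $X_i=\{x_i=0\}$ is an affine space $\mathbb A^{n-1}$. These divisors are distinct, and
their complement is the torus with coordinate ring $A'=k[x_1^{\pm1},\dots,x_n^{\pm1}]$. A unit of $A$
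is therefore a monomial with no zero or pole along any $X_i$, hence a constant. So it is enough to
treat $\eta$.

{\it Finite type.} By homotopy invariance, the Grothendieck group $G_0(X_i\times X)$ is generated by
sheaves $\mathcal O_{X_i}\boxtimes\mathcal G$. Their classes vanish in $G_0(X\times X)$, because
$X_i$ is a principal divisor. The same holds for $X\times X_i$. The localization sequence gives
$G_0(X\times X)=G_0(\mathbb G_m^{2n})=\Z$. As $A^e$ is regular, its finitely generated projective
modules are stably free. So $A$ is resolved by a finite complex, and Proposition \ref{prop:finite} applies.

{\it Exactness.} Regard $A$ as a subring of $A'$, with $w=\ell/m$. For $g\in A$, the form
$m(\partial g/\partial x_i)\,\eta$ is, up to sign, the differential of the regular form
$g\bigwedge_{j\ne i}dx_j$. Let $i\geq2$. The elements $g=x_iw$ and $g=x_1x_iw$ show that $x_i\eta$
and $x_1x_i\eta$ are exact. Next,
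$$
m\,\frac{\partial(x_1^2w)}{\partial x_1}=-x_1-\sum_{i\ge2}x_1x_i,\qquad
m\,\frac{\partial(x_1w)}{\partial x_1}=-2-x_1-2\sum_{i\ge2}x_i.
$$
The first identity shows that $x_1\eta$ is exact, and the second then shows that $\eta$ is exact.

{\it Restriction to the torus.} Write $\Lambda'=A'\otimes A'=k[x_i^{\pm1},y_i^{\pm1}]$, with
$\bar x_i=y_i$. Extending scalars from $A^e$ to $\Lambda'$ gives a resolution $C'$ of $A'$ with the
Poincar\'e structure $x_1^{-2}\eta_0\in\rH_n(\Sym C')=\HH_n(A')$. Multiplication by $x_1$ is an
automorphism of $C'$ that takes this structure to $\eta_0$.

Put $v_i=x_i/y_i$ and $c_i=x_iy_i$, so that $\bar v_i=v_i^{-1}$ and $\bar c_i=c_i$. Let $\Theta$ be
the Poincar\'e complex of the universal cover of $(S^1)^n$ over $k[v_1^{\pm1},\dots,v_n^{\pm1}]$.
Its underlying complex is the Koszul complex of the $v_i-1$, so $\Lambda'\otimes\Theta$ resolves $A'$.
Grade $\Lambda'$ by $\Z^n$, giving both $x_i$ and $y_i$ the $i$-th basis vector as degree. The $v_i$ have
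degree zero. So the Poincar\'e structure of $\Lambda'\otimes\Theta$ is a nonzero element of degree
zero in $\HH_n(A')=A'\eta_0$, that is, a scalar multiple of $\eta_0$.

Suppose that $\sigma(A,\eta)=0$. Then $[\Lambda'\otimes\Theta]$ is the image of some $q\in L_n(k)$.
Specializing at $x_i=y_i=1$ shows that $q$ is the class of the manifold $(S^1)^n$, which is a
boundary. Hence $[\Lambda'\otimes\Theta]=0$ in $L_n(\Lambda')$.

{\it Transfer.} The ring $\Lambda'$ is free over $\Lambda''=k[c_i^{\pm1},v_i^{\pm1}]$, with basis
$x_I=\prod_{i\in I}x_i$ for $I\subset\{1,\dots,n\}$. The projection $p:\Lambda'\to\Lambda''$ onto the
summand $I=\emptyset$ commutes with the involution, and $p(\bar x_Ix_J)=\delta_{IJ}c_I$.
So $p(\bar aa')$ is the non-degenerate diagonal form
$$
\Phi=\langle1,c_1\rangle\otimes\cdots\otimes\langle1,c_n\rangle.
$$
Therefore $p$ identifies $\Lambda'$-duals with $\Lambda''$-duals, and restriction of scalars defines
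the Scharlau transfer $L_n(\Lambda')\to L_n(\Lambda'')$. It sends $[\Lambda'\otimes\Theta]$ to
$[\Phi\otimes\Theta]$, which must then vanish.

Extend scalars to $K[v_1^{\pm1},\dots,v_n^{\pm1}]$, where $K=k(c_1,\dots,c_n)$. Projective modules
over Laurent polynomial rings over $K$ are stably free. Applying (L2) $n$ times, we find that $\Phi$
is zero in the Witt group of $K$. But $\Phi$ is anisotropic. Indeed, for polynomials $f_I$ not all
zero, the nonzero terms of $\sum c_If_I^2$ have distinct leading monomials, since the exponents of
these monomials differ modulo $2$. This contradiction proves that $\sigma(A,\eta)\ne0$.
The last assertion follows from Theorem \ref{thm:main}.
\end{proof}

\end{document}
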